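\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SB}{\mathcal{B}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A proof of the exact steepest descent path ansatz for generic
differential equations with polynomial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the exact steepest descent path ansatz of Aoki, Kawai and Takei for generic linear differential equations with polynomial coefficients and a large parameter, of any order and any degree. The inverse Laplace integral along an exact steepest descent path converges and gives the lateral Borel sums of a WKB solution. A Stokes phenomenon occurs exactly when the path arrives at a saddle point with non-zero total weight, and this weight is the Stokes coefficient. No assumption is made on the Stokes graph of the Laplace transformed equation. It may contain infinitely many new Stokes curves, and the path may bifurcate infinitely often.
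\end{abstract}

\section{Introduction}

Exact WKB analysis describes the solutions of a differential equation with a large parameter as Borel sums of its WKB series. For equations of second order it goes back to Voros \cite{Vor83}, and summability off the Stokes curves is well established (see Nikolaev \cite{Nik23} and the references there). Much less is known in higher order. Berk-Nevins-Roberts \cite{BNR82} discovered that new Stokes curves are born where ordinary ones cross. This led to the virtual turning points of Aoki-Kawai-Takei \cite{AKT94} (see also \cite{HKT15}), and the same graphs appear as the spectral networks of Gaiotto-Moore-Neitzke \cite{GMN13}. Kuwagaki \cite{Kuw24} proved their generic existence and Nemes \cite{Nem23} proved summability for a class of higher order equations in suitable domains, while the general picture is stated as a conjecture in \cite{KKRTT24}.

When the coefficients of the equation are linear, the Laplace transform gives an integral representation, and Stokes phenomena can be read off from its steepest descent paths (see Takei \cite{Tak00}). For polynomial coefficients, Aoki-Kawai-Takei \cite{AKT01} proposed to take as integrand the Borel sum of a WKB solution of the Laplace transformed equation. This integrand has Stokes phenomena of its own, so they let the path bifurcate at every Stokes curve that it crosses. They called the resulting tree an exact steepest descent path. Their ansatz is that the integral along it is the Borel sum of a WKB solution of the original equation, and that a Stokes phenomenon occurs precisely when the tree joins two saddle points. They supported it by a study of the bifurcation and by examples. Koike-Takei \cite{KoT02} examined the effect of new Stokes curves on it, and Moteki-Takei \cite{MT17} developed the method for equations that reduce to second order by a middle convolution. We are not aware of a proof of the ansatz that allows arbitrarily many bifurcations, even when the transformed equation has order two.

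In this paper, we prove the ansatz for generic equations of any order and degree. We work with distributions on a finite interval $[0,L)$ of the Borel plane, where the Stokes graph is locally finite and the tree is finite. This is an analytic form of the mass filtration of \cite{GMN13} and \cite{Kuw24}. We first construct the integrand and bound it uniformly in $L$, by an interaction estimate of the kind introduced by Glimm \cite{Gli65}. We then show that the integral along the tree is a piecewise holomorphic function of its starting point. Finally we regard the tree as a rapid decay cycle in the sense of Bloch-Esnault \cite{BE04} and study such cycles by a Morse theory with one Morse function on each sheet. Such a Morse theory was used by Kudomi-Takeuchi \cite{KuT23} for Fourier transforms of holonomic $\mathcal D$-modules without a parameter.

Let us now fix the notation. Let $m,n\geq2$ and $\hbar=\eta^{-1}$, and consider
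\begin{equation}
P=\sum a_{jk}\,x^k(\hbar\partial_x)^j,\qquad
\widehat P=\sum a_{jk}\,(-\hbar\partial_z)^kz^j,\qquad
p(x,z)=\sum a_{jk}\,x^kz^j
\end{equation}
with $a_{jk}\in\CC$. The two operators are related by $\psi(x)=\int e^{\eta xz}\widehat\psi(z)dz$. We assume:
\begin{enumerate}
\item[(A1)] $a_{jk}=0$ if $j/m+k/n>1$, $a_{m0}a_{0n}\neq0$, and $\sum_{j/m+k/n=1}a_{jk}c^k$ has $n$ distinct roots $c$.
\item[(A2)] The discriminant of $p$ with respect to $x$ has only simple zeros.
\end{enumerate}
These conditions define a non-empty Zariski open set of operators with the given Newton triangle. They are unchanged by a rotation of $\eta$, so our results apply to every direction of summation.

The zeros in (A2) are the turning points of $\widehat P$. The roots $x_1(z),\dots,x_n(z)$ of $p(\cdot,z)$ are the sheets of the smooth curve $\Sigma=\{p=0\}$. To each sheet belongs a WKB solution $\widehat\psi_k=\exp(-\eta\int x_kdz)\sum_s\widehat\psi_{k,s}(z)\hbar^s$ of $\widehat P$. A Stokes curve of type $k\to l$ is an arc across which the Borel sum of $\widehat\psi_k$ acquires a non-zero multiple of that of $\widehat\psi_l$. In Section \ref{sec:stokes} we make this precise, and we show that these arcs lie on the ordinary and new Stokes curves of \cite{BNR82} and \cite{GMN13}.

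Fix $x\in\CC$ such that the roots $z_1,\dots,z_m$ of $p(x,\cdot)$ are distinct and none of them is a turning point of $\widehat P$. This excludes only finitely many $x$. The points $s_j=(x,z_j)\in\Sigma$ are called saddle points. A descent path is a path on $\Sigma$ along which
\begin{equation}
\theta_k=(x_k(z)-x)\,dz
\end{equation}
is positive; it may pass through zeros of this form. Let $Z_j\subset\Sigma$ be the set of points reached from $s_j$ by one or more of the following moves: follow a descent path, or pass from the sheet $k$ to the sheet $l$ over a point of a Stokes curve of type $k\to l$. Then $\{s_j\}\cup Z_j$ is the exact steepest descent path through $s_j$.

Suppose that $z_j$ is not on a Stokes curve, and let $k$ be the sheet of $s_j$. We orient the steepest descent path through $s_j$ and give it as weight the Borel sum of $\widehat\psi_k$, normalized at $z_j$. At each Stokes curve we decompose the weight by the connection formula and carry every summand along the descent path of its own sheet. To remove the ambiguity at saddle points and other special points, we shift the path infinitesimally to the left, or to the right, of the direction of descent. We thus obtain two weighted trees $\Gamma_j^+$ and $\Gamma_j^-$ (see Section \ref{sec:trees}). Denoting the weight by $\widehat\Psi$, we set
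\begin{equation}
I_j^\pm(\eta)=\int_{\Gamma_j^\pm}e^{\eta xz}\,\widehat\Psi(z,\eta)\,(1,z,\dots,z^{m-1})\,dz .
\end{equation}

The formal saddle point expansion of $\int e^{\eta xz}\widehat\psi_kdz$ at $s_j$ is a WKB solution $\psi_j$ of $P$. At the fixed point $x$ we write
\begin{equation}
\bigl((\hbar\partial_x)^r\psi_j\bigr)_{0\leq r<m}=e^{\eta xz_j}\sum_{s\geq0}c_s\hbar^{s+1/2},
\qquad u_j(y)=\sum_{s\geq0}\frac{c_s\,y^{s+1/2}}{\Gamma(s+3/2)} .
\end{equation}
We say that $\psi_j$ is Borel summable at $x$ if $u_j$ converges near $0$, continues analytically along $(0,\infty)$, and the Borel sum $e^{\eta xz_j}\eta\int_0^\infty e^{-\eta y}u_j\,dy$ converges absolutely for $\Re\eta\gg0$. Here $u_j$ is a primitive of the Borel transform customary in exact WKB analysis. As the Stokes curves are not assumed to be locally finite, we do not ask for continuation to a strip of fixed width. Our first theorem identifies the integrals.

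\begin{theorem}\label{thm:1}
Assume that $z_j$ is not on a Stokes curve of $\widehat P$. Then $u_j$ converges near $0$ and continues analytically along the upper and the lower side of $(0,\infty)$. There is $R>0$ such that its two boundary values $u_j^\pm$ belong to $e^{Ry}L^2(0,\infty)$, the integrals $I_j^\pm$ converge absolutely for $\Re\eta>R$, and
\begin{equation}
I_j^\pm(\eta)=e^{\eta xz_j}\,\eta\int_0^\infty e^{-\eta y}u_j^\pm(y)\,dy .
\end{equation}
\end{theorem}

The next theorem says that there is no Stokes phenomenon unless the path runs into a saddle point. Its first assertion needs no hypothesis on the position of $z_j$.

\begin{theorem}\label{thm:2}
Assume that $Z_j$ contains no saddle point. Then $\psi_j$, multiplied by a suitable series in $1+\hbar\CC[[\hbar]]$, is Borel summable at $x$. If $z_j$ is not on a Stokes curve of $\widehat P$, then this series can be taken to be $1$ and the Borel sum is $I_j^+=I_j^-$.
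\end{theorem}

For the converse we count the branches with their weights, since several of them may arrive at a saddle point and cancel. Two descent paths arrive at $s_{j'}$. Let the total weights of $\Gamma_j^+$ on them be $a_1$ and $a_2$ times the Borel sum normalized at $z_{j'}$, where $a_1$ belongs to the path from which a left turn leads into the positive direction of $\Gamma_{j'}^\pm$. We set $n_{jj'}(\eta)=a_1-a_2$.

\begin{theorem}\label{thm:3}
Assume that none of $z_1,\dots,z_m$ is on a Stokes curve of $\widehat P$. Then for $\Re\eta\gg0$ we have
\begin{equation}\label{eq:connection}
I_j^+-I_j^-=\sum_{j'=1}^m n_{jj'}\,I_{j'}^- .
\end{equation}
Moreover $\psi_j$ is Borel summable at $x$ if and only if $n_{jj'}=0$ for all $j'$.
\end{theorem}

In particular, a Stokes phenomenon does occur if some saddle point is reached by exactly one branch of non-zero weight. By (A1) the operator $\widehat P$ has no singular point in $\CC$. Operators with finite singular points or multiple turning points are not treated here.

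\section{Preliminaries}

In this section, we introduce the coefficient rings and the local models used in the rest of the paper.

\subsection{Convolution algebras}

For $0<L\leq\infty$ let $\SB_L$ be the convolution algebra of distributions in $y\in(-\infty,L)$ supported in $[0,L)$. A statement holds \emph{at level $L'$} if it holds after restriction to $\SB_{L'}$. We name elements by their Laplace transforms. Thus $\eta$ acts as $\partial_y$, $\hbar$ is the Heaviside function, and $e^{-t\eta}$ is the Dirac mass at $t\geq0$. The valuation $\val u$ is the minimum of the support of $u$, and $\val0=L$. For $L<\infty$ an element of positive valuation is nilpotent. Hence an element which is invertible at some level is invertible. Continuity and holomorphy of $\SB_L$-valued functions are understood in the sense of distributions.

For $R\geq1$ let $\|u\|_L\in[0,\infty]$ be the norm of convolution with $u$ on $L^2((0,L),e^{-2Ry}dy)$. It is submultiplicative, lower semicontinuous, and increasing in $L$. We have $\|e^{-t\eta}u\|_L=e^{-tR}\|u\|_{L-t}$, and therefore
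\begin{equation}\label{eq:gain}
\|uv\|_L\leq\|u\|_{L-\varepsilon}\|v\|_{L-\varepsilon}\qquad\text{if }\val u,\val v\geq\varepsilon .
\end{equation}
By the Paley-Wiener theorem, $\|u\|_\infty=\sup_L\|u\|_L$ is finite if and only if $u$ has a bounded Laplace transform on $\Re\eta>R$, and it is then the supremum of its modulus. In this case $\hbar u\in e^{Ry}L^2(0,\infty)$.

Let $D$ be a disk. We call $u\colon D\to\SB_L$ \emph{analytic in $y$} if $\hbar u$ is the restriction to $D\times[0,L)$ of a function holomorphic near this set. Its Taylor series $\sum u_sy^s/s!$ defines the formal series $\sum u_s\hbar^s$ of $u$. These functions form an algebra, which is stable under $\exp$ and under integration in $z$.

\begin{lemma}\label{lem:analytic}
Let $L<\infty$, and let $r$ be a vector of $\SB_L$-valued holomorphic functions on $D$ with $\sup_D\|r\|_L<\infty$. Assume that
\begin{equation}
\Lambda r=\hbar\bigl(\partial_zr+b_0+b_1(r)+b_2(r,r)\bigr),
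\end{equation}
where $\Lambda(z)$ is an invertible holomorphic matrix and $b_i$ is $i$-linear with coefficients in $\mathcal O(D)[\hbar]$. Then $r$ is analytic in $y$, and its formal series is the unique formal solution.
\end{lemma}

\begin{proof}
Let $\sum r_s\hbar^s$ be the formal solution and define $R_N$ by $r=\sum_{s<N}r_s\hbar^s+\hbar^NR_N$. The $N$-th remainder of $r\otimes r$ is $\sum_{s<N}r_s\otimes R_{N-s}+R_N\otimes r$. The equation says that $\Lambda R_{N+1}$ is the sum of $\partial_zR_N$ and the $N$-th remainder of $b_0+b_1(r)+b_2(r,r)$. Shrink $D$, let $d(z)\leq1$ be the distance to $\partial D$, and set $\rho_N=1+\sup_Dd^N(|r_N|+\|R_N\|_L)$. Cauchy's inequality gives
\begin{equation}
\rho_{N+1}\leq C\Bigl((N+1)\rho_N+\sum_{s+t\leq N}\rho_s\rho_t\Bigr).
\end{equation}
Since $\sum_{s+t\leq N}s!\,t!\leq2(N+1)!$, induction gives $\rho_N\leq C_1^{N+1}N!$. On $(0,L)$ we have $\partial_y^N(\hbar r)=\hbar R_N$, whose $L^2$-norm is at most $C\|R_N\|_L$. The assertion follows.
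\end{proof}

\subsection{Local models}\label{sec:models}

For the vector $v$ with entries $v_s=(-\hbar\partial_z)^s\widehat\psi$ $(0\leq s<n)$, the equation $\widehat P\widehat\psi=0$ reads
\begin{equation}
\nabla v=0,\qquad\nabla=d+\eta(A_0+\hbar A_1+\cdots+\hbar^nA_n)\,dz .
\end{equation}
The $A_t$ are polynomial matrices and $A_0$ has the eigenvalues $x_k$. We set
\begin{equation}
\lambda_k=x_kdz,\qquad X=\diag(\lambda_1,\dots,\lambda_n),\qquad\theta_{ij}=\lambda_i-\lambda_j .
\end{equation}
Away from the turning points $A_0dz$ is holomorphically conjugate to $X$. By (A2), at a turning point there is a coordinate $\zeta$ in which it is conjugate to
\begin{equation}
(\lambda_0+\Omega\,d\zeta)\oplus\diag(\lambda_3,\dots,\lambda_n),\qquad
\Omega=\begin{pmatrix}0&1\\ \zeta&0\end{pmatrix},
\end{equation}
where $\lambda_0=(\lambda_1+\lambda_2)/2$. In both cases we denote this normal form by $A^0$. The next result is classical (see \cite{Was65}, \cite{AKT91} and \cite{AKT94}). We include a proof in the form that we need.

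\begin{proposition}\label{prop:local}
Near every point there is a series $\Phi=\sum\Phi_s(z)\hbar^s$ with $\Phi_0$ invertible and $|\Phi_s|\leq C^{s+1}s!$ such that $\Phi^{-1}\nabla\Phi=d+\eta A^0$.
\end{proposition}

\begin{proof}
We may assume $A_0dz=A^0$, and $z=\zeta$ at a turning point. We have to solve $[A_0,\Phi_0]=0$ and
\begin{equation}
[A_0,\Phi_{s+1}]=-\Phi_s'-\sum_{t\geq1}A_t\Phi_{s+1-t}.
\end{equation}
The matrix $A_0$ is cyclic at each point. So its centralizer $\mathfrak c$ is a subbundle, and the image of $\operatorname{ad}A_0$ is $\mathfrak c^\perp$ for the trace form. Write $\Phi_s=c_s+m_s$, with $c_s$ in $\mathfrak c$ and $m_s$ in a fixed complement. The equation determines $m_{s+1}$, provided that its right hand side is in $\mathfrak c^\perp$. This condition is a linear differential system $\mathcal Lc_s=f'+g$, where $f$ and $g$ are linear in $m_s,\Phi_{s-1},\dots,\Phi_{s-n}$.

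Away from the turning points $\mathcal L$ is non-singular. At a turning point write the $2\times2$ block of $c_s$ as $a+b\Omega$. The only singular row of $\mathcal L$ is $2\zeta b'+b$ plus terms linear in $a$ and $\zeta b$. Hence $\mathcal L$ is Fuchsian, and there is a unique holomorphic solution with prescribed values at the center for the components other than $b$. We take these values to be $1$ for $s=0$ and $0$ for $s>0$.

For the sup norms on the disks of radius $r\in[r_0/2,r_0]$ and $s>0$ we have $|c_s|_r\leq C(|f|_r+|g|_r)$. Near the center this follows from Cauchy's inequality. Elsewhere we solve along radii and remove $f'$ by an integration by parts. Thus $|\Phi_{s+1}|_r\leq C(|\Phi_s'|_r+\sum_{0\leq t\leq n}|\Phi_{s-t}|_r)$, and the bound follows as in Lemma \ref{lem:analytic}.
\end{proof}

We choose disks $U$, called \emph{charts}, near whose closures Proposition \ref{prop:local} holds, so that the concentric disks $U'$ of half the radius cover $\CC$. The turning points are the centers of small disjoint disks in the coordinate $\zeta$, called Airy charts. The closures of the other charts contain no turning point. For large $|z_0|$ we take a chart centered at $z_0$ to have radius $c|z_0|^{-m/n}$. We rescale its coordinate by this factor, and $v_s$ by $|z_0|^{-sm/n}$. By (A1) the rescaled systems are uniformly bounded and their eigenvalues are uniformly separated. So the constants in Proposition \ref{prop:local} are independent of the chart. We can also arrange that each chart meets a bounded number of others.

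In an Airy chart the three rays $\zeta^3\geq0$ form the \emph{tripod}, which cuts the chart into three \emph{sectors}. Any other chart is a single sector with empty tripod, and there we set $M=1$. On a sector of an Airy chart let $M$ be the direct sum of $1_{n-2}$ and the matrix with the two columns
\begin{equation}
e^{\frac23\eta(\omega\zeta)^{3/2}}\begin{pmatrix}f\\-\hbar\partial_\zeta f\end{pmatrix},\qquad
f=\eta^{1/6}\mathrm{Ai}(\eta^{2/3}\omega\zeta),\quad\omega^3=1,\quad|\arg\omega\zeta|\leq\tfrac{2\pi}3 .
\end{equation}
The following are standard properties of the Airy function. For $\Re\eta\geq1$ we have $M^{\pm1}=O(\min(|\zeta|^{-1/4},|\eta|^{1/6}))$. At level $\frac43|\zeta|^{3/2}$ the matrix $M$ is the Borel transform of its asymptotic series. On a ray we have $M^+=M^-S$, where $S$ is triangular with constant diagonal. Its only non-zero off-diagonal entry $S_{ij}$ is a constant multiple of $\exp(-\eta\int_0^\zeta\theta_{ij})$, where $\{i,j\}=\{1,2\}$ and $\int_0^\zeta\theta_{ij}=\frac43|\zeta|^{3/2}$.

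Fix a small $\varepsilon>0$. Cut off the Borel transform of $\Phi$ smoothly between $y=2\varepsilon$ and $y=3\varepsilon$, and let $G_U$ be the product of the result with $M$. We set $\delta=e^{-\varepsilon R}$. From now on $R$ is large, and the constants $C$ are independent of $R$, $L$ and $U$. Then
\begin{equation}\label{eq:model}
\nabla G_U=G_U(\eta X+E),\qquad\val E\geq2\varepsilon,\qquad\|E\|_\infty\leq C\delta .
\end{equation}
Indeed, the error caused by the cutoff is a smooth function of $y$ supported in $y\geq2\varepsilon$, with derivatives of polynomial growth. Its Laplace transform is $O(|\eta|^{-1}e^{-\varepsilon\Re\eta})$, which absorbs the factor $|\eta|^{1/3}$ coming from $M^{\pm1}$.

A formal invertible solution of $\nabla G=\eta GX$ is unique up to a diagonal factor. So on the intersection of two charts the matrix $G_U^{-1}G_{U_1}$ is diagonal at level $2\varepsilon$. It is bounded, together with its inverse, on a fixed half plane. Hence its off-diagonal entries have norm at most $C\delta$. We also take $\varepsilon$ so small that $S$ is diagonal at level $2\varepsilon$ outside $U'$, and that the distance from $U'$ to $\partial U$ for the metric $\min_{i\neq j}|\theta_{ij}|$ is greater than $\varepsilon$.

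\subsection{Trajectories}\label{sec:traj}

Let $\theta_a$ be one of the forms $\theta_{ij}$ $(i\neq j)$ or $\theta_k$. An \emph{$a$-trajectory} is a path along which $\theta_a>0$, and its \emph{length} is $\int\theta_a$. By (A1), trajectories of bounded length starting in a compact set stay in a compact set. On a sector let $w_a$ be the primitive of $\theta_a$ vanishing at the center of the chart.

On compact sets these primitives are subanalytic. At infinity they are sums of convergent Puiseux series and multiples of $\log z$. So their level sets in the sectors belong to a definable family in the o-minimal structure $\RR_{\mathrm{an},\exp}$, and the members of such a family have a bounded number of connected components (see \cite{DM96}). We use this fact in the following form.
\begin{enumerate}
\item[(B1)] The sets $\{\Im w_a=\sigma\}$, and their intersections with one another, with charts, with tripods and with lines, have a uniformly bounded number of components. By Crofton's formula, their Euclidean length inside a disk of radius $r$ is at most $Cr$.
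\end{enumerate}
Consider a path in an Airy chart made of trajectories, which changes its index only when it crosses the tripod transversally, and only through the entry $S_{ij}$. The possible changes are $j\to i$, $(j,k)\to(i,k)$ and $(k,i)\to(k,j)$. Each of them adds $w_{ij}\geq0$ to $w_a$. So along the path $\Im w_a$ is constant and $\Re w_a$ increases, and (B1) gives:
\begin{enumerate}
\item[(B2)] Such a path crosses the tripod a uniformly bounded number of times.
\end{enumerate}

\section{Borel sums of the WKB solutions of the Laplace transformed equation}

In this section, we construct the integrand of the exact steepest descent method and estimate its jumps. A \emph{triangulation} is a locally finite subanalytic triangulation of $\CC$ with real analytic open edges, in which the tripods are unions of edges. The values of a function on the two sides of an edge are marked by $\pm$.

\begin{definition}
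Let $\varepsilon\leq L<\infty$. A \emph{WKB frame of level $L$} consists of a triangulation and, on each open triangle, a holomorphic map $G=(g_1,\dots,g_n)$ to $\mathrm{GL}_n(\SB_L)$, such that $G^{\pm1}$ are continuous on the closed triangle and:
\begin{enumerate}
\item[(F1)] $\nabla G=\eta GX$.
\item[(F2)] On each edge the matrix $J=(G^-)^{-1}G^+$ is \emph{admissible}, that is, $J_{ij}=0$ unless $\theta_{ij}$ is real along the edge.
\item[(F3)] At level $\varepsilon$ the matrices $G_U^{-1}G$ are diagonal.
\end{enumerate}
\end{definition}

The admissible matrices for an edge form a block diagonal algebra. By (F1), $G$ is smooth up to the open edges.

\subsection{Integration along trees and the existence of WKB frames}\label{sec:exist}

Given a WKB frame, we consider one of the following two modules.
\begin{enumerate}
\item[(a)] $\SE=\SB_L^n$, with the connection $\nabla-\eta x\,dz$, the basis $g_k$ and the forms $\theta_k$.
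\item[(b)] $L=\varepsilon$ and $\SE=\operatorname{End}(\SB_\varepsilon^n)$, with the adjoint connection, the basis $g_{ij}=Ge_{ij}G^{-1}$ and the forms $\theta_{ij}$.
\end{enumerate}
In both cases we write $\nabla g_a=\eta\theta_ag_a$. Along an $a$-trajectory with length parameter $t$, the section $e^{-\eta t}g_a$ is flat. An index $a$ is \emph{tangent} to an edge if $\theta_a$ is real along it, and \emph{transversal} otherwise. The indices $(i,i)$ are always tangent. We subdivide so that the zeros of the forms $\theta_a\not\equiv0$ are vertices and a transversal $\theta_a$ is nowhere real along the open edge. By (F2), $g_a^-$ is a combination of those $g_b^+$ for which $\Im\theta_b=\Im\theta_a$ along the edge. If $a$ is transversal, these $b$-trajectories cross the edge in the same direction as the $a$-trajectories.

Let $\theta_a\not\equiv0$ and $v\in\SB_Lg_a(z)$. We carry $v$ as a flat section along the $a$-trajectory from $z$ to the first edge. There we expand it in the basis of the next triangle and repeat the process with each summand. This defines a tree $\Gamma(z,v)$, whose arcs carry flat sections called \emph{weights}. We call $z$ \emph{generic} if no path obtained in this way hits a vertex.

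A change of index made in $U'$ through the entry $S_{ij}$ is called an Airy change. Define the cost of a path as its length plus $\varepsilon$ times the number of its other changes. By (F3) the valuation of a weight is at least the cost. By (B2), and since it takes a definite length to go from $U'$ to $\partial U$, a path of bounded cost makes a bounded number of changes. Hence the part of the tree with non-zero weight is finite. Tracing paths backwards from the vertices, we see in the same way that the points from which a vertex is reached at a cost below a given bound form a locally finite union of trajectories.

\begin{lemma}\label{lem:transport}
Let $F$ be an $\SE^*$-valued holomorphic $1$-form on each triangle and $b$ an $\SE^*$-valued function on each edge. Assume that they are continuous on the closed triangles and edges, that they are smooth away from the vertices, and that $\nabla b=F^+-F^-$ on the transversal $g_a$. For generic $z$ set
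\begin{equation}
\kappa(z)v=\int_{\Gamma(z,v)}F+\sum\pm b(v').
\end{equation}
Here the sum is over the crossings of edges, $v'$ is the arriving weight, and the sign is $+$ for a crossing from $-$ to $+$. Then, after a subdivision with $b=0$ on the new edges, each $\kappa g_a$ with $\theta_a\not\equiv0$ is holomorphic on the open triangles and continuous on the closed ones. Moreover $(\nabla\kappa+F)g_a=0$, and $\kappa^--\kappa^+=b$ on the transversal $g_a$.
\end{lemma}

\begin{proof}
The part of $\Gamma(z,g_a(z))$ of cost less than $L$ depends subanalytically on $z$. After a subdivision its combinatorial type is constant on each triangle. Its crossing points are then monotone functions of $\Im\int^z\theta_a$, which are smooth near generic points. So $\kappa g_a$ is smooth near generic points and extends continuously to the closed triangles. The relation $\kappa^--\kappa^+=b$ holds at generic points of an edge by the definition of the tree, and hence on the whole edge.

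Set $\omega_a=(\nabla\kappa+F)g_a=d(\kappa g_a)-\eta\theta_a\kappa g_a+Fg_a$. This form vanishes along the $a$-trajectories, so $\omega_a=c(g_a)\Im\theta_a$ for a linear form $c$. Since $Fg_a$ is a holomorphic $1$-form, we have $d\omega_a=\eta\theta_a\wedge\omega_a$. This says that $c(v)$ is constant along each arc with weight $v$. Along an edge, $\nabla\kappa+F$ has the same restriction from both sides on the transversal vectors, by the hypothesis on $b$. Since $\Im\theta_a=\Im\theta_b$ there for the indices which are linked, $c(v)$ is additive at each crossing. The weights vanish at the ends of the tree, so $c=0$. Thus $\omega_a=0$ off a locally finite union of arcs, and its $(0,1)$-part is $\bar\partial(\kappa g_a)$. We add these arcs to the edges.
\end{proof}

The proof shows that the weighted trees converge when generic points tend to a point of a closed triangle with $\Im\int\theta_a$ monotone. We call the limits \emph{limit trees}. Their arcs may pass through vertices and run along edges.

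\begin{proposition}\label{prop:exist}
There is a family of WKB frames of all finite levels which is compatible with restriction.
\end{proposition}

\begin{proof}
Take a triangulation in which each triangle lies in a sector. The models $G_U$ form a frame of level $2\varepsilon$. Let $G$ be a frame of level $L\geq2\varepsilon$ and set $L_1=L-\varepsilon/2$. It suffices to construct a frame of level $L_1+\varepsilon$ which agrees with $G$ at level $L_1$.

Cut off $G$ smoothly between $y=L_1$ and $y=L$, and regard the result $\widetilde G$ at level $L_1+\varepsilon$. Set $\iota=e^{-L_1\eta}$. The ideal generated by $\iota$ has square zero and is isomorphic to $\SB_\varepsilon$. Let $J_0$ be the admissible part of $(\widetilde G^-)^{-1}\widetilde G^+$. We define $F$ and $b$, with values in $\operatorname{End}(\SB_\varepsilon^n)$, by
\begin{equation}
\nabla\widetilde G=\eta\widetilde GX+\iota F\widetilde G,\qquad
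\widetilde G^+=(1+\iota b)\widetilde G^-J_0 .
\end{equation}
Differentiating the second relation along the edge, we obtain
\begin{equation}
\iota(F^+-F^--\nabla b)\widetilde G^-J_0=(1+\iota b)\widetilde G^-\bigl(dJ_0+\eta[X,J_0]\bigr).
\end{equation}
So $F^+-F^--\nabla b$ is admissible in the basis $G^-$. We identify the module (b) with its dual by the trace. Then the admissible elements are those which vanish on the transversal $g_{ij}$, and Lemma \ref{lem:transport} applies. It gives the off-diagonal entries of an endomorphism $\kappa$ such that $\nabla\kappa=-F$ and $b+\kappa^+-\kappa^-$ is admissible. For the diagonal entries we take primitives of those of $-F$ on each triangle. Then $(1+\iota\kappa)\widetilde G$ satisfies (F1), (F2) and (F3).
\end{proof}

\subsection{Uniform estimates}

We fix the frames of Proposition \ref{prop:exist}. On a sector of $U$ we write $G=G_U(1+h)D$, where $D$ is diagonal and $h$ has zero diagonal. Then $\val h\geq\varepsilon$. By (F1) and \eqref{eq:model}, the connection has the diagonal matrix $\eta X+\diag(E+Eh)$ in the basis $G_U(1+h)$, and
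\begin{equation}\label{eq:bulk}
dh_{ij}+\eta\theta_{ij}h_{ij}=-(E+Eh)_{ij}+h_{ij}(E+Eh)_{jj}\qquad(i\neq j).
\end{equation}
Set $[h]=h^+-h^-$, and $[h]=Sh^+S^{-1}-h^-$ on the tripod. Condition (F2) says that $(1+h^-)^{-1}[h]$ is admissible. With $q(h)=h(1+h)^{-1}$ this means
\begin{equation}\label{eq:jump}
[h]_{ij}=\bigl(q(h^-)[h]\bigr)_{ij}\qquad\text{for transversal }(i,j).
\end{equation}
In particular, inside the sectors $h$ jumps only across components $\gamma$ of level sets $\{\Im w_{ij}=\sigma\}$. We set
\begin{equation}\label{eq:nu}
\nu(L)=\sup_U\Bigl(\sup_{U'}\|h\|_L+\sum_\gamma\sup_{\gamma\cap U'}\|[h]\|_L\Bigr).
\end{equation}

\begin{proposition}\label{prop:estimate}
If $R$ is large, then $\nu(L)\leq C\delta$ for all $L$. The same bound holds with $U$ in place of $U'$ in \eqref{eq:nu}.
\end{proposition}

\begin{proof}
Set $\nu=\nu(L-\varepsilon)+\delta$. We show that if $\nu$ is smaller than a fixed constant, then
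\begin{equation}\label{eq:rec}
\nu(L)\leq C(\delta+\nu^2).
\end{equation}
Since $\nu(L)=0$ for $L\leq\varepsilon$, the first assertion then follows by induction.

First we pass from $U'$ to $U$. On $U\cap U_1'$ the matrix $h$ of $U$ is obtained from the matrix $h_1$ of $U_1$ by normalizing the columns of $G_U^{-1}G_{U_1}(1+h_1)$. So it is a uniformly Lipschitz function of small $h_1$, with value $O(\delta)$ at $h_1=0$. By (B1), each curve of $U_1$, and its tripod, shares arcs with a bounded number of curves of $U$. Writing $|\gamma|=\sup_\gamma\|[h]\|_{L-\varepsilon}$, we obtain
\begin{equation}\label{eq:whole}
\sup_U\|h\|_{L-\varepsilon}+\sum_\gamma|\gamma|\leq C\nu .
\end{equation}
This also reduces the second assertion to the first. By \eqref{eq:gain} and \eqref{eq:jump}, the transversal entries of $[h]$ satisfy
\begin{equation}\label{eq:transv}
\|[h]_{ij}\|_L\leq C\nu|\gamma|\ \text{ on }\gamma,\qquad
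\|[h]_{ij}\|_L\leq C\nu^2\ \text{ on the tripod}.
\end{equation}

Next consider a vertex inside a sector. Orient the curves $\gamma$ through it and let $+$ be the left side. Let $\Delta_\gamma$ be the value of $[h]$ on $\gamma$ just after the vertex minus its value just before. Going around the vertex, we find $\sum_\gamma\Delta_\gamma=0$. The change of $h^-$ along $\gamma$ at the vertex is a sum of jumps across the other curves. So by \eqref{eq:jump} the transversal entries of $\Delta_\gamma$ have $L$-norm at most $C(\nu\|\Delta_\gamma\|_{L-\varepsilon}+|\gamma|\sum_{\gamma'\neq\gamma}|\gamma'|)$. Each pair $i\neq j$ is tangent to only one curve through the vertex. Hence $\sum\Delta_\gamma=0$ expresses the tangent entries by the transversal ones. Summing and absorbing the term with the small factor $\nu$, we obtain the interaction estimate
\begin{equation}\label{eq:glimm}
\sum_\gamma\|\Delta_\gamma\|_L\leq C\sum_{\gamma\neq\gamma'}|\gamma||\gamma'|,
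\end{equation}
where the sums are over the curves through the vertex. By (B1) the total over all vertices in $U$ is at most $C\nu^2$.

Now consider a vertex on the tripod other than the turning point. Written in a common basis, the jumps around it again sum to zero. Take a class of indices which are transversal to the tripod and have the same form $\Im\theta_a$ along it. The projection onto this class commutes with conjugation by $S$, and its trajectories all cross the tripod in the same direction. We apply this projection to the sum of the jumps. By \eqref{eq:jump}, the contributions of the two edges of the tripod cancel up to $C\nu\sum|\gamma|$, summed over the curves ending at the vertex, because the changes of $h^\pm$ are sums of jumps across these curves. Using \eqref{eq:transv}, we conclude that the tangent entries $[h]_a$ on the outgoing $a$-trajectories are obtained from those on the incoming ones by conjugation with $S^{\pm1}$, up to an error of $L$-norm $C\nu\sum|\gamma|$. The total of these errors is at most $C\nu^2$.

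Finally fix $\sigma\neq0$, so that the sets $\{\Im w_a=\sigma\}$, $a=(i,j)$, avoid the center of $U$. Suppose that functions $u_a$ on these sets solve $du_a+\eta\theta_au_a=0$ and cross the tripod by conjugation with $S^{\pm1}$, up to source terms and jumps of total $L$-norm $e(\sigma)$. Starting from a point of $U'$, we integrate backwards for the length $\varepsilon$. We stay in $U$, and by (B2) we use a bounded number of paths. Hence
\begin{equation}\label{eq:back}
\sup_{U'}\|u\|_L\leq C\Bigl(\delta\sup_U\|u\|_{L-\varepsilon}+e(\sigma)\Bigr).
\end{equation}
We apply this twice. First let $\sigma$ be generic and $u_a=h_a$. By \eqref{eq:bulk}, \eqref{eq:transv} and (B1) we have $e(\sigma)\leq C(\delta+\nu^2)$. By semicontinuity we get $\|h\|_L\leq C(\delta+\nu^2)$ on all of $U'$. Secondly let $u_a$ be the jump of $h_a$ across $\{\Im w_a=\sigma\}$. The jump of the right hand side of \eqref{eq:bulk} across $\gamma$ has $L$-norm at most $C\delta|\gamma|$. With the two estimates at the vertices this gives $\sum_\sigma e(\sigma)\leq C\nu^2$. Summing \eqref{eq:back} over $\sigma\neq0$ and using \eqref{eq:whole}, we bound the contribution of the tangent entries to \eqref{eq:nu} by $C\nu^2$. The transversal entries are covered by \eqref{eq:transv}. The curves with $\sigma=0$ are bounded in number, and on them $\|[h]\|_L\leq2\sup_{U'}\|h\|_L$. This proves \eqref{eq:rec}.
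\end{proof}

\subsection{Stokes curves}\label{sec:stokes}

\begin{definition}
For $k\neq l$, a \emph{Stokes curve of type $k\to l$} is a closed edge of one of our frames on which $J_{lk}$ or $(J^{-1})_{lk}$ is not identically zero.
\end{definition}

Let $z_0$ be a point other than a turning point. A set $T$ of sheets is \emph{closed at $z_0$} if no Stokes curve through $z_0$ has a type $k\to l$ with $k\in T$ and $l\notin T$. Set $V_T=\bigoplus_{k\in T}\SB_Lg_k$. Let $Q=(x_k^s)_{s,k}$ be the matrix of eigenvectors of $A_0$. In the basis $Q$ we have $\nabla=d+\eta X+B$, with $B$ polynomial in $\hbar$. We split matrices into blocks, with the index $1$ for $T$ and $2$ for its complement.

\begin{proposition}\label{prop:sum}
Let $T$ be closed at $z_0$. At each level $L$, on a disk around $z_0$, the module $V_T$ is spanned by the columns of $Q\binom1r$ for a matrix $r$ which is analytic in $y$. Moreover $\|r(z_0)\|_\infty<\infty$ for large $R$.
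\end{proposition}

\begin{proof}
As $\Re\eta\to\infty$, the matrix $Q^{-1}G_U$ tends to an invertible diagonal matrix, uniformly near $z_0$. So by Proposition \ref{prop:estimate}, on each triangle $V_T$ has the stated form with $r$ bounded independently of $L$. Since $T$ is closed, $r$ is continuous across the edges at $z_0$, and hence holomorphic near $z_0$. Since $V_T$ is stable under $\nabla$, we have
\begin{equation}\label{eq:riccati}
dr+\eta(X_2r-rX_1)+B_{21}+B_{22}r-rB_{11}-rB_{12}r=0 ,
\end{equation}
and Lemma \ref{lem:analytic} applies.
\end{proof}

If $z_0$ is on no Stokes curve, we can take $T=\{k\}$. Then
\begin{equation}\label{eq:normalized}
g=Q\binom1r\exp\Bigl(-\int_{z_0}^z(B_{11}+B_{12}r)\Bigr)
\end{equation}
generates $\SB_Lg_k$, satisfies $\nabla g=\eta\lambda_kg$, is analytic in $y$ at every level, and has $\|g(z_0)\|_\infty<\infty$. The formal series of the first entry of $g\exp(-\eta\int_{z_0}^z\lambda_k)$ is what we call the WKB solution $\widehat\psi_k$ normalized at $z_0$. So the columns of $G$ give the Borel sums of the WKB solutions up to normalization, and the matrices $J$ are their connection formulas.

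We now compare our Stokes curves with the classical ones. Let $\SW$ be the smallest set of triples $(z;j\to i)$ with the following properties. It contains the rays of the tripods, with the type of $S_{ij}$. It is stable under following paths with $\theta_{ij}>0$. If it contains $(z;j\to k)$ and $(z;k\to i)$ with $i\neq j$, then it contains $(z;j\to i)$. Over a turning point the two merging sheets count as one. The last rule is the creation of new Stokes curves in \cite{BNR82} and \cite{GMN13}.

We shall use the following observation here and in Section \ref{sec:trees}.
\begin{enumerate}
\item[(O)] Let $\mu$ be a holomorphic form near a turning point, different from $\lambda_0$ at that point. Exactly two paths on which $\lambda_i-\mu>0$, $i\in\{1,2\}$, leave the point. They are tangent to each other and lie on opposite sheets, in one sector or in the two closed sectors along one ray. Since $S$ is triangular, the two corresponding columns of $M$ form a basis of the Airy block at the turning point. The same holds for $\mu-\lambda_i$ and the rows of $M^{-1}$.
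\end{enumerate}

\begin{proposition}
Every Stokes curve is contained in $\SW$. In particular, the hypothesis of Theorem \ref{thm:2} holds if it holds for the set $Z_j$ formed with $\SW$.
\end{proposition}

\begin{proof}
Fix a level. Orient a Stokes edge of type $j\to i$ by $\theta_{ij}>0$, and call it bad if it is not contained in $\SW$. Its initial point $z$ is then not in $\SW$ for this type. By (F1) we have $dJ_{ij}+\eta\theta_{ij}J_{ij}=0$, and likewise for $J^{-1}$. So the valuation increases along the edge by its length.

Let $\mu$ be the least valuation at $z$ of an entry of some $J^{\pm1}$ whose type is not in $\SW$ at $z$. We claim that it is attained on an edge arriving at $z$. The entries whose types are in $\SW$, together with the diagonal blocks, form an algebra. At a level slightly above $\mu$, the other entries are annihilated by all entries outside the diagonal blocks. The product of the matrices $J$ around $z$ is $1$, and at this level the other entries enter it linearly. If those on the arriving edges vanished, then so would those on the leaving edges, since only one edge leaves for each type; at a turning point we use (O). This proves the claim.

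Thus every bad edge is preceded by a bad edge with smaller initial valuation. We obtain an infinite chain of distinct edges of total length at most $L$, which contradicts local finiteness.
\end{proof}

\section{Exact steepest descent paths and Stokes phenomena}

In this section, we use the module (a) of Section \ref{sec:exist}. We apply Lemma \ref{lem:transport} with $b=0$ and with the vector of forms
\begin{equation}
F(v)=v_0\,(1,z,\dots,z^{m-1})\,dz .
\end{equation}
Thus $\kappa(z)v=\int_{\Gamma(z,v)}F$, and $\kappa g_k$ can jump only across $k$-trajectories.

\subsection{Weighted trees and a Morse theory for cycles}\label{sec:trees}

\begin{proposition}\label{prop:converge}
Let $R$ be large, $z\in U'$, and let $v$ be a column of $G_U(1+h)$ at $z$. For every tree or limit tree starting from $(z,v)$, the sum over its arcs of the integrals of $(1+|z'|)^m\|v(z')\|_L|dz'|$ is bounded independently of $L$ and of $z\in U'$. So is the sum of the norms of the weights at any given point other than a turning point.
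\end{proposition}

\begin{proof}
By semicontinuity we may assume that $z$ is generic. Cut the tree into steps of length $\varepsilon_1$, where $\varepsilon_1>0$ is so small that a step starting in the inner disk of any chart stays in that chart. This is possible because $\min_k|\theta_k|$ has finitely many zeros and is comparable to $|z|^{m/n}|dz|$ at infinity.

During one step we write the weights in the basis $G_U(1+h)$ of its chart, and we let $c$ be the initial coefficient. We apply Proposition \ref{prop:estimate}. Along a trajectory the coefficient is multiplied by $e^{-\eta t}$ and by a bounded factor. Across the curves $\gamma$ the basis changes by $1+O(|\gamma|)$, where $\sum|\gamma|\leq C\delta$. Across the tripod it changes by $S+O(\delta)$. By (B1) and (B2), a bounded number of paths arise by Airy changes only, and after the length $t$ their coefficients have norm at most $Ce^{-Rt}\|c\|_L$. The branches which leave these paths by other changes have coefficients whose norms, multiplied by $e^{Rt}$, sum to at most $C\delta\|c\|_L$. We repeat the argument for these branches and sum a geometric series. The result is that the sum, over all branches of the step, of the supremum of $e^{Rt}$ times the norm of the coefficient is at most $C\|c\|_L$.

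A change of chart costs a bounded factor. Hence the total norm after $N$ steps is at most $(Ce^{-\varepsilon_1R})^N$, which is at most $2^{-N}$ for large $R$. In the $N$-th step $|z'|=O(N)$. The norm of $G_U$ in the original basis grows polynomially at infinity. At a turning point it is $O(|\zeta|^{-1/4})$, which has bounded integrals along trajectories by (B1). The assertions follow.
\end{proof}

Let $s_j$ lie on the sheet $k$, and choose a coordinate $\tau$ near $z_j$ such that
\begin{equation}
w=\int_{z_j}^z\theta_k=\tau^2 .
\end{equation}
Assume that $z_j$ is on no Stokes curve, and let $g$ be the vector \eqref{eq:normalized} for $z_0=z_j$. Fix a level $L$ and a small $t_0>0$, and set $\tau_\sigma=\sqrt{t_0+i\sigma}$. We define $\Gamma_j^\pm$ at level $L$ as the sum of the segment $[-\tau_0,\tau_0]$ with the weight $e^{-\eta\tau^2}g$ and of
\begin{equation}
e^{-\eta t_0}\lim_{\sigma\to\pm0}\bigl(\Gamma(\tau_\sigma,g)-\Gamma(-\tau_\sigma,g)\bigr).
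\end{equation}
This is independent of $t_0$ and compatible with restriction of the level. In the limit $L\to\infty$ we obtain a countable union of arcs in $\Sigma$ with a $\SB_\infty^n$-valued weight. By Proposition \ref{prop:converge} and monotone convergence, the norm $\|\cdot\|_\infty$ of this weight is integrable against $(1+|z|)^m|dz|$. The Laplace transform of its first entry is the function $e^{\eta x(z-z_j)}\widehat\Psi(z,\eta)$ of the introduction. Hence $I_j^\pm$ converges absolutely for $\Re\eta>R$, and
\begin{equation}\label{eq:I}
I_j^\pm=e^{\eta xz_j}\int_{\Gamma_j^\pm}F,\qquad\Bigl\|\int_{\Gamma_j^\pm}F\Bigr\|_\infty<\infty .
\end{equation}

By a \emph{cycle} of level $L$ we mean a finite sum of weighted trajectories whose boundary, as a chain in $\CC$ with coefficients in $\SB_L^n$, is zero. Here the weight on a $k$-trajectory is a flat multiple of the vector $g_k$ of an adjacent triangle. For example, $\Gamma_j^\pm$ is a cycle. Given a cycle, we subdivide so that its arcs are edges, and we choose a side of each edge $e$. By (F2) the total weight on $e$ is a sum $\sum_kc_{e,k}g_k$ over the tangent indices. We orient the pair $(e,k)$ by $\theta_k>0$ and take the sign of $c_{e,k}$ accordingly. The valuation of $c_{e,k}$ plays the role of a Morse function on the sheet $k$. The next lemma says that it attains its minimum at a critical point.

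\begin{lemma}\label{lem:morse}
For every non-zero cycle there are a saddle point and $\mu<L$ with the following property. At this point and on its sheet, the two leaving coefficients have valuation $\mu$ and the two arriving ones have valuation greater than $\mu$.
\end{lemma}

\begin{proof}
Let $\mu<L$ be the least valuation of all the $c_{e,k}$ at all points. The valuation increases along $(e,k)$ by the length until it reaches $L$. So $\mu$ is attained at the initial vertex $z$ of some pair, and all the pairs arriving at $z$ have valuation greater than $\mu$ there. Since the boundary vanishes, the sum of the vectors $c_{e,k}g_k$ over the pairs leaving $z$ has valuation greater than $\mu$.

Suppose that there is no saddle point over $z$. Then exactly $n$ trajectories leave $z$, and the corresponding vectors $g_k(z)$ form a basis of $\SB_L^n$. At a turning point this follows from (O) and (F3). At any other point it holds because the matrices $J(z)$ are diagonal at a small level. So all the leaving coefficients have valuation greater than $\mu$, which is a contradiction.

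Hence there is a saddle point over $z$. It lies on a single sheet, and $z$ is not a turning point. The same argument shows that the leaving coefficients on the other sheets have valuation greater than $\mu$, and that so does a combination, with unit coefficients, of the two on the sheet of the saddle point. Therefore both of these have valuation $\mu$.
\end{proof}

\begin{corollary}\label{cor:cont}
Assume that $Z_j$ contains no saddle point. Let $z$ be a point other than a turning point, and let $T$ be the set of the sheets of $Z_j$ over $z$. Then the limits of $\kappa$ at $z$ from all the adjacent triangles agree on $V_T(z)$.
\end{corollary}

\begin{proof}
The set $T$ is closed at $z$, so $V_T(z)$ does not depend on the triangle. For $v\in V_T(z)$, each limit of $\kappa v$ is the integral of $F$ over a sum of limit trees with the boundary $-(z,v)$. Their arcs of non-zero weight lie in $Z_j$, because Stokes curves are closed sets. The difference of two such sums is a cycle.

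Let $s_{j'}$ be a saddle point and $T_1$ the set of the sheets of $Z_j$ over $z_{j'}$. This set is closed at $z_{j'}$ and does not contain the sheet of $s_{j'}$. The weights on the edges at $z_{j'}$ lie in $V_{T_1}$, so their coefficients on the sheet of $s_{j'}$ vanish. By Lemma \ref{lem:morse} the cycle is zero.
\end{proof}

\subsection{The proof of Theorem \ref{thm:1}}\label{sec:proof1}

Fix $L>2$. We take $t_0$ so small that $g$ is analytic in $y$ on a neighborhood of $|\tau|^2\leq2t_0$ which meets no Stokes curve of level $L$. Define $H(\tau,y)$ and $K(\tau,y)$ by
\begin{equation}
H\,d\tau=\hbar F(g),\qquad K=\hbar\,\kappa g .
\end{equation}
The function $H$ extends holomorphically in $y$ near $[0,L)$. By Lemma \ref{lem:transport},
\begin{equation}\label{eq:K}
dK=\partial_yK\,dw-H\,d\tau ,
\end{equation}
and $K$ is continuous across the edges transversal to $k$. The other edges lie on finitely many level sets of $\Im w$. So, as a distribution in $y$, $K$ is holomorphic in $\tau$ near $\pm\tau_0$ off the real axis, and has limits on both sides of it.

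Taking the limits from $\pm\Im w>0$, we have
\begin{equation}\label{eq:u}
\hbar\int_{\Gamma_j^\pm}F=\int_{-\tau_0}^{\tau_0}e^{-\eta\tau^2}H\,d\tau
+e^{-\eta t_0}\bigl(K^\pm(\tau_0)-K^\pm(-\tau_0)\bigr).
\end{equation}
By \eqref{eq:K} the right hand side is independent of $t_0$. Replacing $t_0$ by $2t_0$, we see that for $0<y<2t_0$ it equals $\int_{-\sqrt y}^{\sqrt y}H(\tau,y-\tau^2)d\tau$. Expand $H$ in its Taylor series and compare
\begin{equation}
\int_{-\sqrt y}^{\sqrt y}\tau^{2a}\frac{(y-\tau^2)^s}{s!}\,d\tau
=\frac{\Gamma(a+\frac12)\,y^{a+s+1/2}}{\Gamma(a+s+\frac32)}
\end{equation}
with $\int_\RR\tau^{2a}\hbar^se^{-\eta\tau^2}d\tau=\Gamma(a+\frac12)\hbar^{a+s+1/2}$. Since $\hbar\partial_x$ acts on the formal integral as multiplication of the integrand by $z$, we find that $u_j$ converges near $0$ and equals \eqref{eq:u} on $(0,2t_0)$.

For $y=t+i\sigma$, with $t_0<t<L-1$ and small $\sigma\neq0$, set
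\begin{equation}\label{eq:cont}
\widetilde u(y)=\int_{-\tau_\sigma}^{\tau_\sigma}H(\tau,y-\tau^2)\,d\tau
+K(\tau_\sigma,t-t_0)-K(-\tau_\sigma,t-t_0).
\end{equation}
By \eqref{eq:K} we have $\partial_\sigma\bigl(K(\pm\tau_\sigma,\cdot)\bigr)=i\partial_yK\mp H\,\partial_\sigma\tau_\sigma$. The terms with $H$ cancel the derivatives of the limits of integration in \eqref{eq:cont}. Hence $\partial_\sigma\widetilde u=i\partial_t\widetilde u$, and the distribution $\widetilde u$ is a holomorphic function on each side of the real axis. Its boundary values are \eqref{eq:u}. On $(t_0,2t_0)$ they coincide with $u_j$, so $\widetilde u$ is the analytic continuation of $u_j$. Since $L$ is arbitrary, we obtain $u_j^\pm=\hbar\int_{\Gamma_j^\pm}F$ on $(0,\infty)$. Together with \eqref{eq:I}, this proves Theorem \ref{thm:1}. \qed

\subsection{The proofs of Theorems \ref{thm:2} and \ref{thm:3}}

We begin with Theorem \ref{thm:2}. Suppose first that $z_j$ is on no Stokes curve. The points $\pm\tau_0$ on the sheet $k$ belong to $Z_j$, so $K^+=K^-$ there by Corollary \ref{cor:cont}. By \eqref{eq:u} we have $u_j^+=u_j^-$. Two holomorphic functions with the same boundary value from opposite sides continue each other. Hence $u_j$ is analytic along $(0,\infty)$, and the assertion follows from Theorem \ref{thm:1}.

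Now let $z_j$ be arbitrary. Let $T'$ be the set of the sheets of $Z_j$ over $z_j$. Then $k\notin T'$, and both $T'$ and $T=T'\cup\{k\}$ are closed at $z_j$. We claim that $\kappa|_{V_{T'}}$ is analytic in $y$ near $z_j$, in the basis of Proposition \ref{prop:sum}. Along an edge at $z_j$, the jump of $\kappa$ is flat and vanishes on the transversal vectors. Its value on a tangent $g_l$ with $l\in T'$ vanishes at $z_j$ by Corollary \ref{cor:cont}. By flatness it vanishes near $z_j$ at level $L-1$. As $L$ is arbitrary, $\kappa|_{V_{T'}}$ is holomorphic near $z_j$ at each level. It is bounded by Proposition \ref{prop:converge}. With the blocks taken for $T'$, its matrix $\kappa'=\kappa Q\binom1r$ satisfies
\begin{equation}
d\kappa'=\kappa'\bigl(\eta\diag(\theta_l)_{l\in T'}+B_{11}+B_{12}r\bigr)-F\Bigl(Q\binom1r\Bigr).
\end{equation}
The forms $\theta_l$ with $l\in T'$ do not vanish at $z_j$. So Lemma \ref{lem:analytic} applies to the pair $(r,\kappa')$, by this equation and \eqref{eq:riccati}, and the claim follows.

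Let $e$ be the $k$-th vector of the basis of $V_T$ in Proposition \ref{prop:sum}. It generates $V_T/V_{T'}$, and $\nabla e\equiv(\eta\lambda_k+\alpha)e$ modulo $V_{T'}$ for a form $\alpha$ analytic in $y$. Here $\nabla$ is the untwisted connection. Set $g=e\exp(-\int_{z_j}^z\alpha)$. Then
\begin{equation}
\nabla g=\eta\lambda_kg+\beta ,
\end{equation}
where $\beta$ is a $V_{T'}$-valued form, and $g$ and $\beta$ are analytic in $y$. We now define
\begin{equation}
H\,d\tau=\hbar\bigl(F(g)-\kappa\beta\bigr),\qquad K=\hbar\,\kappa g .
\end{equation}
By the claim, $H$ extends holomorphically in $y$ near $[0,L)$, and \eqref{eq:K} holds again. By the claim, Lemma \ref{lem:transport} and Corollary \ref{cor:cont}, $K$ is continuous, and hence holomorphic, near $\pm\tau_0$.

Let $u$ be the right hand side of \eqref{eq:u} for these $H$ and $K$. Formula \eqref{eq:cont} shows as before that $u$ is analytic on $(0,\infty)$. Letting $t_0\to0$, we get $u=K(+0)-K(-0)$. So $\|\eta u\|_\infty<\infty$ by Propositions \ref{prop:sum} and \ref{prop:converge}. Near $0$, the function $u$ corresponds to the formal expansion of $\int e^{-\eta w}(F(g)-\kappa\beta)$, and it remains to identify this expansion.

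By the uniqueness of the formal solution of \eqref{eq:riccati}, the formal modules $V_T$ and $V_{T'}$ are spanned by the formal WKB vectors of their sheets. So the formal series of $g$ is $\widehat g+f$, where $f\in V_{T'}$ and $\widehat g$ is a formal solution of $\nabla\widehat g=\eta\lambda_k\widehat g$. Then $\nabla f=\eta\lambda_kf+\beta$, and hence
\begin{equation}
e^{-\eta w}\bigl(F(g)-\kappa\beta\bigr)=e^{-\eta w}F(\widehat g)-d\bigl(e^{-\eta w}\kappa f\bigr).
\end{equation}
The saddle point expansion of an exact form is zero. Moreover $\widehat g$ differs from the normalized formal solution by a factor in $1+\hbar\CC[[\hbar]]$. This proves Theorem \ref{thm:2}. \qed

\medskip

We turn to Theorem \ref{thm:3}. Fix a level $L$. For a cycle and a saddle point $s_{j'}$, let $a_1,a_2$ be the arriving coefficients and $b_1,b_2$ the leaving ones, with respect to the vector \eqref{eq:normalized} normalized at $z_{j'}$. Here $b_1$ belongs to the direction $\tau>0$. A left turn leads from the path of $a_1$ to that of $b_1$, and a right turn leads from the path of $a_2$ to that of $b_1$.

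There is no bifurcation near $z_{j'}$, and a branch with $\sigma>0$ turns left there while a branch with $\sigma<0$ turns right. Hence at $s_{j'}$ we have
\begin{equation}
b_1=a_1+\delta_{jj'}\ \text{ for }\Gamma_j^+,\qquad
b_1=a_2+\delta_{jj'}\ \text{ for }\Gamma_j^- .
\end{equation}
Let $N_{jj'}\in\SB_L$ be the value of $a_1-a_2$ for $\Gamma_j^+$. Then the cycle
\begin{equation}
\Gamma_j^+-\Gamma_j^--\sum_{j'}N_{jj'}\Gamma_{j'}^-
\end{equation}
satisfies $b_1=a_2$ at every saddle point. By Lemma \ref{lem:morse} it is zero. Integrating $F$ and letting $L\to\infty$, we obtain
\begin{equation}\label{eq:borelconn}
u_j^+-u_j^-=\sum_{j'}N_{jj'}\,u_{j'}^-\qquad\text{in }\SB_\infty^m .
\end{equation}
By Proposition \ref{prop:converge} we have $\|N_{jj'}\|_\infty<\infty$, and by definition $n_{jj'}=e^{\eta x(z_j-z_{j'})}N_{jj'}$. So the Laplace transform of \eqref{eq:borelconn} gives \eqref{eq:connection}.

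By Theorem \ref{thm:1}, $\psi_j$ is Borel summable at $x$ if and only if $u_j^+=u_j^-$. It therefore remains to show that $u_1^-,\dots,u_m^-$ are linearly independent over $\SB_\infty$. By Section \ref{sec:proof1}, at a small level we have
\begin{equation}
\eta^{3/2}u_{j'}^-=c_{j'}\,(1,z_{j'},\dots,z_{j'}^{m-1})+(\text{a continuous function of }y\geq0),\qquad c_{j'}\in\CC\setminus\{0\}.
\end{equation}
Since the $z_{j'}$ are distinct, the matrix of the constant terms is invertible. By the Volterra series, the matrix with the rows $u_{j'}^-$ is invertible at this level, and hence over $\SB_\infty$. This proves Theorem \ref{thm:3}. \qed

\begin{thebibliography}{KKRTT24}

\bibitem[AKT91]{AKT91} T. Aoki, T. Kawai and Y. Takei, \emph{The Bender-Wu analysis and the Voros theory}, in Special Functions (Okayama, 1990), Springer, 1991, 1--29.

\bibitem[AKT94]{AKT94} T. Aoki, T. Kawai and Y. Takei, \emph{New turning points in the exact WKB analysis for higher-order ordinary differential equations}, in Analyse alg\'ebrique des perturbations singuli\`eres I, Hermann, 1994, 69--84.

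\bibitem[AKT01]{AKT01} T. Aoki, T. Kawai and Y. Takei, \emph{On the exact steepest descent method: a new method for the description of Stokes curves}, J. Math. Phys. \textbf{42} (2001), 3691--3713.

\bibitem[BNR82]{BNR82} H. L. Berk, W. M. Nevins and K. V. Roberts, \emph{New Stokes' line in WKB theory}, J. Math. Phys. \textbf{23} (1982), 988--1002.

\bibitem[BE04]{BE04} S. Bloch and H. Esnault, \emph{Homology for irregular connections}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 357--371.

\bibitem[DM96]{DM96} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem[GMN13]{GMN13} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e \textbf{14} (2013), 1643--1731.

\bibitem[Gli65]{Gli65} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.

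\bibitem[HKT15]{HKT15} N. Honda, T. Kawai and Y. Takei, \emph{Virtual Turning Points}, Springer, 2015.

\bibitem[KKRTT24]{KKRTT24} C. Kineider, G. Kydonakis, E. Rogozinnikov, V. Tatitscheff and A. Thomas, \emph{Spectral networks: bridging higher-rank Teichm\"uller theory and BPS states}, arXiv:2412.03588.

\bibitem[KoT02]{KoT02} T. Koike and Y. Takei, \emph{The effect of new Stokes curves in the exact steepest descent method}, in Microlocal Analysis and Complex Fourier Analysis, World Scientific, 2002.

\bibitem[KuT23]{KuT23} K. Kudomi and K. Takeuchi, \emph{A Morse theoretical approach to Fourier transforms of holonomic $\mathcal D$-modules in dimension one}, arXiv preprint, 2023.

\bibitem[Kuw24]{Kuw24} T. Kuwagaki, \emph{On the generic existence of WKB spectral networks/Stokes graphs}, arXiv:2408.05399.

\bibitem[MT17]{MT17} T. Moteki and Y. Takei, \emph{Stokes geometry of higher order linear ordinary differential equations and middle convolution}, Adv. Math. \textbf{310} (2017), 327--376.

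\bibitem[Nem23]{Nem23} G. Nemes, \emph{On the Borel summability of formal solutions of certain higher-order linear ordinary differential equations}, arXiv:2312.14449.

\bibitem[Nik23]{Nik23} N. Nikolaev, \emph{Existence and uniqueness of exact WKB solutions for second-order singularly perturbed linear ODEs}, Comm. Math. Phys. \textbf{400} (2023), 463--517.

\bibitem[Tak00]{Tak00} Y. Takei, \emph{Integral representation for ordinary differential equations of Laplace type and exact WKB analysis}, RIMS K\^oky\^uroku \textbf{1168} (2000).

\bibitem[Vor83]{Vor83} A. Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e Sect. A \textbf{39} (1983), 211--338.

\bibitem[Was65]{Was65} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.

\end{thebibliography}

\end{document}
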